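\documentclass[12pt]{article}
\usepackage{a4wide,amssymb,amsmath}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}

\def\fg{\mathfrak{g}}
\def\fh{\mathfrak{h}}
\def\fn{\mathfrak{n}}
\def\ft{\mathfrak{t}}
\def\fa{\mathfrak{a}}
\def\fm{\mathfrak{m}}
\def\fz{\mathfrak{z}}
\def\d{\delta}
\def\s{\sigma}
\def\l{\lambda}
\def\t{\otimes}
\def\ra{\rightarrow}
\def\bK{\overline{K}}
\def\hA{\widehat{A}}
\def\hS{\widehat{S}}
\def\ad{{\rm ad}\,}
\def\gr{{\rm gr}\,}
\def\Hom{{\rm Hom}}
\def\Ext{{\rm Ext}}

\begin{document}

\title{The isomorphism problem for enveloping algebras of solvable Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\fg$ and $\fh$ be finite dimensional Lie algebras over a field $K$ of characteristic zero, with $\fg$ {\em solvable}. We prove that if $U(\fg)$ and $U(\fh)$ are isomorphic as {\em associative} $K$-algebras, then $\fg\simeq\fh$. This was known for nilpotent Lie algebras and for some special solvable ones. The same conclusion holds if $U(\fg)$ and $U(\fh)$ are only {\em derived equivalent}, or if they become isomorphic after tensoring with a Weyl algebra with polynomial coefficients. We view the enveloping algebra of the nilradical as the ring of invariants of commuting locally nilpotent derivations with slices. An isomorphism need {\em not} preserve this ring, but we show that it does so to leading order, and that this is enough.

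{\em Mathematics subject classification 2020: 17B35, 17B30, 16S30, 16W25, 16E35.}

$${\bf Contents}$$
\begin{enumerate}
\item Introduction.
\item The nilradical and commuting locally nilpotent derivations.
\item Isomorphisms of the associated graded algebras are linear.
\item The isomorphism theorem.
\item Derived equivalences.
\item Cancellation of Weyl algebras with polynomial coefficients.
\end{enumerate}
\end{abstract}

\section{Introduction}

We begin with the notation used in all sections. The field $K$ has characteristic zero and is otherwise {\em arbitrary}, $\bK$ is its algebraic closure, $\t=\t_K$, Lie algebras are finite dimensional, and modules are left modules. For Lie algebras $\fg$ and $\fh$ we put $A:=U(\fg)$ and $A':=U(\fh)$. When $\fg$ is solvable, $\fn$ is its {\em nilradical} and
$$\ft:=\fg/\fn,\qquad V:=\fn/[\fn,\fn],\qquad J:=\fn A=A\fn .$$
The same objects for $\fh$ carry a prime. Recall that $\fn$ consists of the ad-nilpotent elements of $\fg$, contains $[\fg,\fg]$, and commutes with field extensions. Finally, $A_n$ is the $n$'th Weyl algebra and $P_m$ is the polynomial algebra in $m$ variables.

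The {\em isomorphism problem} asks whether $U(\fg)\simeq U(\fh)$ implies $\fg\simeq\fh$; see \cite{RU,CPRW} for its history. In positive characteristic there are counterexamples \cite{RU}. In characteristic zero the answer is positive in dimension three \cite{Mal,CKL}, and for solvable Lie algebras of dimension four and certain metabelian ones \cite{VSU}. Campos, Petersen, Robert-Nicoud and Wierstra \cite{CPRW} settled the {\em nilpotent} case. Tikaradze \cite{Tik} used reduction modulo large primes to recover $\fg$ from the derived category of $U(\fg)$ for a class of algebraic Lie algebras. To our knowledge, the solvable case has remained open.

Theorem \ref{main} settles it: {\em if $\fg$ is solvable and $U(\fg)\simeq U(\fh)$ then $\fg\simeq\fh$}. The Lie algebra $\fg$ need not be algebraic or split. As a consequence, the enveloping algebra of an {\em arbitrary} Lie algebra determines its largest solvable quotient (Corollary \ref{quot}).

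Theorem \ref{derived} shows that {\em a solvable Lie algebra is determined even by the derived category of its modules}. Theorem \ref{cancel} shows that it is determined by $U(\fg)\t A_n\t P_m$. We do not settle the isomorphism problem for non-solvable Lie algebras.

The proof in \cite{CPRW} passes to the completion of $U(\fg)$ at the augmentation ideal, which sees only the largest nilpotent quotient of $\fg$. We complete at $J$ instead (Proposition \ref{links}). This retains all of $\fg$, but the leading term of an isomorphism is now a matrix over the polynomial algebra $A/J$, and one has to prove that it is {\em constant}. Here we use an idea of Bavula \cite{Bav}: commuting locally nilpotent derivations with slices present an algebra as an iterated Ore extension of their ring of invariants, and this ring is also the fixed ring of their exponentials. In a suitable factor algebra the exponentials are induced by {\em normal} elements. This forces ad-nilpotent elements to be invariants (Theorem \ref{adnil}), and the leading term to be constant (Corollary \ref{linear}). The higher terms are then removed by the retraction argument of \cite{CPRW}, which we prove in the form that we need.

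{\it Remark}. The problem cannot be solved by passing to skew fields of fractions. For an algebraic solvable Lie algebra over $\bK$, that skew field depends only on two integers, by theorems of Borho, Joseph and McConnell (see the introduction of \cite{Prem}).

\section{The nilradical and commuting locally nilpotent derivations}

We use the following part of Bavula's results.

\begin{theorem}\label{slice}
{\rm \cite{Bav}} Let $\d_1,\ldots,\d_s$ be commuting locally nilpotent derivations of a $K$-algebra $B$ that have slices $x_1,\ldots,x_s\in B$, i.e. $\d_i(x_j)=\d_{ij}$. Put $B^\d:=\cap_i\ker(\d_i)$ and $\s_i:=e^{\d_i}$. Then $B=\oplus_{\alpha\in\mathbb{N}^s}B^\d x^\alpha$, the algebra $B^\d$ is the fixed ring of the automorphisms $\s_1,\ldots,\s_s$, and $\d_i=\sum_{k\geq1}(-1)^{k+1}(\s_i-1)^k/k$.
\end{theorem}

A {\em character} of $\fg$ is an element $\l\in(\fg/[\fg,\fg])^*$. Let $K_\l$ be the corresponding one-dimensional $A$-module and $\fm_\l$ its annihilator, so that $\fm_0$ is the augmentation ideal. The rule $\d_\l(x):=\l(x)$, $x\in\fg$, defines a derivation of $A$. These derivations commute and are locally nilpotent, and $\s_\l:=e^{\d_\l}$ is the automorphism $x\mapsto x+\l(x)$. The automorphisms $\s_\l$ permute the one-dimensional modules {\em transitively}.

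\begin{corollary}\label{fixed}
Let $\fa\supseteq[\fg,\fg]$ be an ideal of $\fg$, let $\l_1,\ldots,\l_s$ be a basis of $(\fg/\fa)^*$, and let $W$ be a $K$-algebra. The fixed ring of the automorphisms $\s_{\l_i}\t1$ of $U(\fg)\t W$ is $U(\fa)\t W$.
\end{corollary}

{\it Proof}. Elements $x_j\in\fg$ with $\l_i(x_j)=\d_{ij}$ are slices. The algebra $U(\fa)\t W$ consists of invariants, and $U(\fg)\t W=\oplus_\alpha(U(\fa)\t W)x^\alpha$ by the PBW theorem. Compare this with the decomposition in Theorem \ref{slice}. $\Box$

Thus, for solvable $\fg$, the algebra $U(\fn)$ is a ring of invariants. The next two examples show the difficulty in recovering it from $A$.

{\it Example}. Let $\fg$ have the basis $t,x,y,z,w$ and the nonzero brackets $[t,x]=x$, $[t,y]=-y$, $[x,y]=z$. The element $tz+xy$ is central in $A$. The automorphism that fixes $t,x,y,z$ and sends $w$ to $w+tz+xy$ does {\em not} preserve $U(\fn)$.

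{\it Example}. Let $\fg$ have the basis $t,x,y$ with $[t,x]=x$, $[t,y]=y$, $[x,y]=0$. For $u:=y+tx$ we have $[t,u]=u$ and $[u,x]=x^2$. So $A$ is an Ore extension, by the same element $t$, of both the polynomial algebra $K[x,y]$ and the {\em noncommutative} algebra generated by $x$ and $u$.

In the rest of this section $\fg$ is solvable. Put $\fn_0:=\fg$, $\fn_1:=\fn$ and $\fn_{i+1}:=[\fn,\fn_i]$ for $i\geq1$. Then $[\fn_i,\fn_j]\subseteq\fn_{i+j}$ for all $i,j\geq0$. The graded Lie algebra
$$\gr\fg:=\oplus_{i\geq0}\,\fn_i/\fn_{i+1}=\ft\oplus V\oplus\cdots$$
is generated by $\ft$ and $V$, and $\ft$ is abelian. Fix an ordered basis of $\fg$ that contains a basis of each $\fn_i$. Give the basis elements in $\fn_i\backslash\fn_{i+1}$ the {\em level} $i$, and let the level of a product be the sum of the levels of its factors.

\begin{lemma}\label{filt}
The ordered monomials of level $\geq m$ form a basis of $J^m$. Hence $\gr A:=\oplus_{m\geq0}J^m/J^{m+1}$ is canonically isomorphic to $U(\gr\fg)$.
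\end{lemma}

{\it Proof}. Let $F^m$ be the span of all products of basis elements of level $\geq m$. Replacing $xy$ by $yx+[x,y]$ does not lower the level, so the ordered products of level $\geq m$ form a basis of $F^m$. From $F^1=J$ and $F^iF^j\subseteq F^{i+j}$ we get $J^m\subseteq F^m$. From $\fn_i\subseteq J^i$ we get $F^m\subseteq J^m$. The natural homomorphism $U(\gr\fg)\ra\gr A$ therefore maps a basis to a basis. $\Box$

Suppose that $K=\bK$. A {\em weight} of $V$ is an element $\l\in\ft^*$ such that $K_\l$ is a $\ft$-submodule of $V$. As $\ft$ is abelian, it is equivalent to ask that $K_\l$ be a factor module of $V$. Call two distinct characters $\chi,\eta$ {\em linked} if $\Ext^1_A(K_\chi,K_\eta)\neq0$ or $\Ext^1_A(K_\eta,K_\chi)\neq0$. This relation can also be read from the ideals of $A$, since
\begin{equation}\label{ext}
\Ext^1_A(K_\chi,K_\eta)\simeq\big((\fm_\chi\cap\fm_\eta)/\fm_\eta\fm_\chi\big)^* .
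\end{equation}
Links in solvable enveloping algebras were studied in general by Brown \cite{Br}. We need only the following easy case.

\begin{proposition}\label{links}
Let $K=\bK$, and let $\Lambda\subseteq\ft^*$ be the subgroup generated by the weights of $V$.
\begin{enumerate}
\item The weights of $V$ span $\ft^*$.
\item $\Lambda$ is the set of characters that can be joined to $0$ by a chain of links.
\item $J=\cap_{\l\in\Lambda}\fm_\l$.
\end{enumerate}
\end{proposition}

{\it Proof}. 1. Suppose that all weights vanish at $x\in\fg$. Then $x$ acts nilpotently on $V$, and hence on each $\fn_i/\fn_{i+1}$, $i\geq1$, which is a factor module of $V^{\t i}$. It acts as zero on $\ft$. So $\ad x$ is nilpotent, and $x\in\fn$.

2. We have $\Ext^1_A(K_\chi,K_{\chi+\l})=H^1(\fg,K_\l)$. Let $\l\neq0$. If $\l(x)\neq0$ for some $x\in\fn$, then $x$ acts invertibly on the standard cochain complex and as zero on its cohomology, so $H^1(\fg,K_\l)=0$. If $\l(\fn)=0$, then $H^*(\ft,K_\l)=0$ for the same reason, and the five-term exact sequence gives $H^1(\fg,K_\l)\simeq\Hom_\ft(V,K_\l)$. So $\chi$ and $\chi+\l$ are linked iff $\l$ or $-\l$ is a weight of $V$.

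3. We have $A/J=S(\ft)$, and $\Lambda$ is Zariski dense in $\ft^*$ by statement 1. $\Box$

For arbitrary $K$ we have $J=A\cap(J\t\bK)$. Therefore {\em the ideal $J$ is determined by the algebra $A$ and its augmentation}.

\section{Isomorphisms of the associated graded algebras are linear}

The next lemma is standard.

\begin{lemma}\label{normal}
Let $\d$ be a locally nilpotent derivation of a $K$-algebra $B$ without zero divisors. If $\d(w)\in wB$ then $\d(w)=0$.
\end{lemma}

{\it Proof}. For $b\neq0$ let $\deg b$ be the largest $i$ with $\d^i(b)\neq0$. If $\deg a=i$ and $\deg b=j$, then $\d^{i+j}(ab)={i+j\choose i}\d^i(a)\d^j(b)\neq0$ and $\d^{i+j+1}(ab)=0$. So $\deg$ is additive. An equality $\d(w)=wb\neq0$ would give $\deg b=-1$. $\Box$

For solvable $\fg$, the factor algebra of $\gr\fg$ by its components of degree $\geq2$ is the semidirect product $\ft\ltimes V$, with $V$ abelian.

\begin{theorem}\label{adnil}
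Let $\fg$ be solvable, $n\geq0$, and $B:=U(\ft\ltimes V)\t A_n$. If $f\in B$ and the inner derivation $\ad f$ of $B$ is locally nilpotent, then $f\in S(V)\t A_n$.
\end{theorem}

{\it Proof}. We may assume that $K=\bK$. The algebra $B$ has no zero divisors, since it has a filtration with polynomial associated graded algebra. Let $\l$ be a weight of $V$, and choose $0\neq w\in V$ with $[t,w]=\l(t)w$ for all $t\in\ft$. Then
\begin{equation}\label{wind}
bw=w\,\s_\l(b)\qquad\mbox{for all }b\in B,
\end{equation}
as one checks for $b$ in $\ft$, $V$ and $A_n$. Hence $[f,w]=w(\s_\l(f)-f)\in wB$. By Lemma \ref{normal}, $\s_\l(f)=f$. The weights contain a basis of $\ft^*$ (Proposition \ref{links}), so Corollary \ref{fixed} applies. $\Box$

\begin{corollary}\label{linear}
Let $\fg$ and $\fh$ be solvable, and let $\Phi:U(\gr\fg)\ra U(\gr\fh)$ be an isomorphism of graded algebras that respects the augmentations. Then $\Phi(\gr\fg)=\gr\fh$.
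\end{corollary}

{\it Proof}. The epimorphism $U(\gr\fh)\ra U(\ft'\ltimes V')$ is bijective in degrees $0$ and $1$. These two components are $S(\ft')$ and $V'\t S(\ft')$.

Let $v\in V$. The derivation $\ad v$ is nilpotent on $\gr\fg$, hence locally nilpotent on $U(\gr\fg)$. So $\ad\Phi(v)$ is locally nilpotent on $U(\gr\fh)$ and on its factor algebra $U(\ft'\ltimes V')$. Since $\Phi(v)$ has degree $1$, Theorem \ref{adnil} gives $\Phi(v)\in V'$. By symmetry, $\Phi(V)=V'$.

Let $t\in\ft$ and $p:=\Phi(t)\in S(\ft')$. From $[t,V]\subseteq V$ we get $[p,V']\subseteq V'$. Extend the scalars to $\bK$, and let $w\in V'$ be an eigenvector of weight $\l$. By (\ref{wind}), $w(\s_\l(p)-p)\in V'$, so $\s_\l(p)-p$ is a scalar. By the last formula of Theorem \ref{slice}, $\d_\l(p)$ is a scalar. The weights span $(\ft')^*$, so all partial derivatives of $p$ are constant. As $p$ lies in the augmentation ideal, $p\in\ft'$. By symmetry, $\Phi(\ft)=\ft'$.

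It remains to recall that $\ft$ and $V$ generate $\gr\fg$, and that $\ft'$ and $V'$ generate $\gr\fh$. $\Box$

\section{The isomorphism theorem}

In this section we pass from $\gr\fg\simeq\gr\fh$ to $\fg\simeq\fh$. The method is to take the logarithm of an isomorphism and to project it onto the Lie algebra. It is due to \cite{CPRW}, where it is carried out for deformation complexes of homotopy algebras.

Let $E=E_0\oplus\cdots\oplus E_c$ be a finite dimensional graded vector space. We call $i$ the {\em level} of $E_i$, and extend this grading to the symmetric algebra $S(E)=\oplus_{i\geq0}S_i$. Put $\hS:=\prod_{i\geq0}S_i$. Let $X$ be $E$ or $\hS$. An $r$-linear map $f:X^r\ra X$ has {\em order} $\geq k$ if
$$f(X_{\geq i_1},\ldots,X_{\geq i_r})\subseteq X_{\geq i_1+\cdots+i_r+k}\qquad\mbox{for all }i_1,\ldots,i_r\geq0.$$
We write $f\equiv_k f'$ if $f-f'$ has order $\geq k$. A series of maps whose orders tend to infinity converges.

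The linear maps $g:X\ra X$ with $g\equiv_11$ form a group $\Gamma(X)$. Each of them is $e^a$, where $a=\log g$ has order $\geq1$. The group acts on bilinear maps of order $\geq0$ by $(g\cdot f)(x,y):=g f(g^{-1}x,g^{-1}y)$. Put
$$(L_af)(x,y):=af(x,y)-f(ax,y)-f(x,ay).$$
The three summands of the operator $L_a$ commute and raise the order. Hence $e^a\cdot f=e^{L_a}f$.

\begin{lemma}\label{log}
Let $a$ have order $\geq1$, let $f$ have order $\geq0$, and let $k\geq1$. Then $e^a\cdot f\equiv_kf$ iff $L_af\equiv_k0$. In this case $e^a\cdot f-f\equiv_{k+1}L_af$.
\end{lemma}

{\it Proof}. We have $e^a\cdot f-f=(1+\frac{L_a}{2!}+\frac{L_a^2}{3!}+\cdots)L_af$. The operator in brackets is invertible, and both it and its inverse differ from $1$ by operators that raise the order. $\Box$

Let $\mu$ be a Lie bracket of order $\geq0$ on $E$. Transport the product of $U(E,\mu)$ to $S(E)$ by the symmetrization map, and denote it by $m_\mu$. Computing in a free Lie algebra, one sees that $m_\mu(x_1\cdots x_p,\,y_1\cdots y_q)$ is a linear combination, with coefficients independent of $\mu$, of products in $S(E)$ of iterated brackets. Each $x_i$ and each $y_j$ occurs exactly once in every such product. So $m_\mu$ has order $\geq0$ and extends to $\hS$. Changing one bracket at a time, we also get, for a second Lie bracket $\nu$ of order $\geq0$,
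\begin{equation}\label{univ}
\mu\equiv_k\nu\quad\Longrightarrow\quad m_\mu\equiv_km_\nu .
\end{equation}
Let $[\cdot,\cdot]_\mu$ be the commutator for $m_\mu$, and let $\pi:\hS\ra E$ be the projection onto the first symmetric power. The map $\pi$ has order $\geq0$. Symmetrization commutes with the adjoint action \cite[Section 2.4]{Dix}, and this action preserves each symmetric power. Therefore
\begin{equation}\label{retr}
\pi([x,u]_\mu)=\mu(x,\pi(u)),\qquad x\in E,\ u\in\hS .
\end{equation}

\begin{proposition}\label{lift}
Let $\mu$ and $\nu$ be Lie brackets of order $\geq0$ on $E$ with $\mu\equiv_1\nu$. If $\psi\cdot m_\mu=m_\nu$ for some $\psi\in\Gamma(\hS)$, then $g\cdot\mu=\nu$ for some $g\in\Gamma(E)$.
\end{proposition}

{\it Proof}. Suppose that $\mu\equiv_k\nu$ with $k\geq1$. We use descending induction on $k$. If $k>c$ then $\mu=\nu$.

Put $a:=\log\psi$. By (\ref{univ}) and Lemma \ref{log}, $L_am_\mu\equiv_{k+1}m_\nu-m_\mu$. Evaluate this at $(x,y)$ and at $(y,x)$, where $x\in E_i$ and $y\in E_j$, and subtract. We obtain
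$$a\mu(x,y)-[ax,y]_\mu-[x,ay]_\mu\equiv\nu(x,y)-\mu(x,y)\mod\hS_{\geq i+j+k+1}.$$
The map $b:=\pi a|_E:E\ra E$ has order $\geq1$. Applying $\pi$ and using (\ref{retr}), we get
$$L_b\mu\equiv_{k+1}\nu-\mu .$$
In particular, $L_b\mu\equiv_k0$. By Lemma \ref{log}, the Lie bracket $\mu_1:=e^b\cdot\mu$ satisfies $\mu_1\equiv_{k+1}\nu$.

The automorphism $S(e^b)$ of the symmetric algebra extends to an element of $\Gamma(\hS)$ that carries $m_\mu$ to $m_{\mu_1}$. So $\psi S(e^b)^{-1}$ carries $m_{\mu_1}$ to $m_\nu$, and the induction hypothesis applies to $\mu_1$ and $\nu$. $\Box$

Put $\hA:=\varprojlim A/J^m$. Call an isomorphism $\hA\ra\hA'$ {\em admissible} if it is the limit of algebra isomorphisms $A/J^m\ra A'/J'^m$ that respect the augmentations.

\begin{theorem}\label{main}
Let $\fg$ and $\fh$ be Lie algebras over $K$, with $\fg$ solvable. Then these conditions are equivalent:
\begin{enumerate}
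\item $\fg\simeq\fh$.
\item $U(\fg)\simeq U(\fh)$ as associative $K$-algebras.
\item $\fh$ is solvable and there is an admissible isomorphism $\hA\ra\hA'$.
\end{enumerate}
\end{theorem}

{\it Proof}. $(1\Rightarrow2)$ is clear.

$(2\Rightarrow3)$ A Lie algebra is solvable iff all its finite dimensional simple modules over $\bK$ are one-dimensional (use Lie's theorem in one direction and the adjoint module in the other). So $\fh$ is solvable. Let $\varphi:A\ra A'$ be an isomorphism. Composing it with some $\s_\l$, we may assume that it respects the augmentations. By Proposition \ref{links}, $\varphi(J)=J'$.

$(3\Rightarrow1)$ An admissible isomorphism $\varphi$ induces an isomorphism $\gr A\ra\gr A'$ that respects the augmentations. By Lemma \ref{filt} and Corollary \ref{linear}, it comes from an isomorphism $\gr\fg\ra\gr\fh$. Use it to identify these two Lie algebras, and call the result $E$.

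Choose filtered linear isomorphisms $E\ra\fg$ and $E\ra\fh$ that induce the identity on the associated graded spaces. The brackets of $\fg$ and $\fh$ become brackets $\mu$ and $\nu$ of order $\geq0$ on $E$, and $\mu\equiv_1\nu$.

The symmetrization of a monomial differs from the corresponding ordered monomial by shorter monomials of at least the same level. So, by Lemma \ref{filt}, symmetrization maps $S(E)_{\geq m}$ onto $J^m$. It thus identifies $(\hS,m_\mu)$ with $\hA$, and likewise $(\hS,m_\nu)$ with $\hA'$. On the associated graded spaces both identifications are the symmetrization map of the graded Lie algebra $E$. Hence $\varphi$ becomes an element $\psi\in\Gamma(\hS)$ with $\psi\cdot m_\mu=m_\nu$. By Proposition \ref{lift}, $\fg\simeq\fh$. $\Box$

{\it Example}. Take $K=\mathbb{R}$. By Theorem \ref{main}, a simply connected solvable Lie group is determined by its algebra of real left invariant differential operators.

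For any Lie algebra $\fg$, let $\fg^\infty$ be the intersection of its derived series. Then $\fg/\fg^\infty$ is the largest solvable quotient of $\fg$.

\begin{corollary}\label{quot}
Let $\fg$ and $\fh$ be arbitrary Lie algebras over $K$. If $U(\fg)\simeq U(\fh)$ then $\fg/\fg^\infty\simeq\fh/\fh^\infty$.
\end{corollary}

{\it Proof}. By Lie's theorem, a finite dimensional $A\t\bK$-module has only one-dimensional composition factors iff it is killed by $\fg^\infty$. By Harish-Chandra's theorem \cite[Theorem 2.5.7]{Dix}, finite dimensional modules separate the elements of an enveloping algebra. So $\fg^\infty A$ is the intersection of the annihilators in $A$ of the modules just described. This description uses only the algebra $A$. Hence $U(\fg/\fg^\infty)\simeq U(\fh/\fh^\infty)$, and Theorem \ref{main} applies. $\Box$

\section{Derived equivalences}

Two $K$-algebras are {\em derived equivalent} if the bounded derived categories of their modules are equivalent as $K$-linear triangulated categories. Morita equivalent algebras are derived equivalent.

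Suppose that $A$ and $A'$ are derived equivalent. By Rickard's theorem \cite{Ric}, there are bounded complexes $T$ of $A'$-$A$-bimodules and $T'$ of $A$-$A'$-bimodules, perfect on either side, such that $T'\t^L_{A'}T\simeq A$ and $T\t^L_AT'\simeq A'$ in the derived categories of bimodules. Put
$$F:=T\t^L_A-,\qquad G:=T'\t^L_{A'}- .$$
These data extend to $\bK$. Call a complex {\em finite} if its total cohomology is finite dimensional. As $T$ and $T'$ are perfect, $F$ and $G$ preserve finite complexes.

Similarly, let $R$ be a polynomial algebra and let $N$ be a complex of $A$-$R$-bimodules that is perfect over $R$. Then $F(N)$ is perfect over $R$, and $F$ commutes with taking derived fibres at the points of ${\rm Spec}\,R$. Recall that if one fibre of a perfect complex is concentrated in degree $0$, then near that point the complex is a vector bundle placed in degree $0$.

The use of negative $\Ext$ groups in the next proof is modelled on the treatment of point objects by Bondal and Orlov \cite{BO}.

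\begin{lemma}\label{heart}
Let $K=\bK$ and let $\fg$ be solvable. After a shift, $F$ and $G$ restrict to mutually inverse equivalences between the categories of finite dimensional modules. Moreover, $\fh$ is solvable.
\end{lemma}

{\it Proof}. Let $M\neq0$ be a finite dimensional $A'$-module and $C:=G(M)$. Put $R:=S(\fg/[\fg,\fg])$, so that the points of ${\rm Spec}\,R$ over $K$ are the characters of $\fg$. Let $x\in\fg$ act on $C\t R$ as $x\t1+1\t x$. The fibre of $F(C\t R)$ at $\eta$ is $F(C\t K_\eta)$, and at $\eta=0$ it is $M$. So there is a nonempty open set $\Omega$ of characters such that $F(C\t K_\eta)$ is concentrated in degree $0$ for all $\eta\in\Omega$.

Let $i\leq j$ be the least and the greatest degrees in which $C$ has cohomology. By Lie's theorem, $H^j(C)$ has a one-dimensional factor module and $H^i(C)$ has a one-dimensional submodule. So $\Hom_A(H^j(C),H^i(C)\t K_\l)\neq0$ for some character $\l$. Choose $\eta\in\Omega\cap(\Omega-\l)$. In the derived category,
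$$\Hom\big(C\t K_\eta,\,(C\t K_{\eta+\l})[i-j]\big)\simeq\Hom_A\big(H^j(C),\,H^i(C)\t K_\l\big)\neq0 .$$
Applying $F$, we get a nonzero group $\Ext^{i-j}$ between two modules. Hence $i=j$.

So $G(M)$ is concentrated in one degree. Applying this to $M\oplus K_0$, we see that the degree does not depend on $M$. After a shift it is $0$. Then $H^r(G(X))\simeq G(H^r(X))$ for every finite complex $X$. Taking $X=F(N)$, with $N$ a finite dimensional $A$-module, we see that $F(N)$ is concentrated in degree $0$. This proves the first claim.

The finite dimensional simple $A'$-modules are therefore the modules $F(K_\eta)$. They are the fibres of the vector bundle $F(R)$, so they all have the same dimension. One of them is the trivial module. So all are one-dimensional, and $\fh$ is solvable. $\Box$

\begin{theorem}\label{derived}
Let $\fg$ and $\fh$ be Lie algebras over $K$, with $\fg$ solvable. If $U(\fg)$ and $U(\fh)$ are derived equivalent then $\fg\simeq\fh$.
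\end{theorem}

{\it Proof}. Apply Lemma \ref{heart} over $\bK$, and shift $T$ and $T'$ accordingly. Then $\fh$ is solvable and $F(K_0)$ is a one-dimensional module. Twisting by an automorphism $\s_\l$ of $A'$, we may assume that it is trivial. Over $\bK$, the functor $F$ induces a bijection of characters that preserves links, so it maps $\Lambda$ onto $\Lambda'$.

Put $Q_m:=F(A/J^m)$. All geometric fibres of $Q_1$ over the polynomial algebra $A/J$ are one-dimensional and lie in degree $0$. So $Q_1$ is a free right $A/J$-module of rank one. Let $e_1$ be a generator. For each $i$, the complex
$$F(J^i/J^{i+1})=Q_1\t^L_{A/J}J^i/J^{i+1}=e_1\t J^i/J^{i+1}$$
lies in degree $0$. Hence every $Q_m$ is an $A'$-$A/J^m$-bimodule, and the maps $Q_{m+1}\ra Q_m$ are onto. Lift $e_1$ to a compatible sequence $e_m\in Q_m$. The map $A/J^m\ra Q_m$, $a\mapsto e_ma$, sends $J^i/J^m$ into $F(J^i/J^m)$ and is bijective on the successive factors. So it is bijective. The rule $a'e_m=e_m\varphi_m(a')$ now defines compatible homomorphisms $\varphi_m:A'\ra A/J^m$.

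For a homomorphism $\chi:A/J\ra\bK$, the functor $F$ sends the module given by $\chi$ to the module given by $\chi\varphi_1$. So the maps $\varphi_m$ respect the augmentations, and $\ker(\varphi_1)=J'$ by Proposition \ref{links}. Hence $\varphi_m$ factors through $A'/J'^m$. In the same way, $G$ gives homomorphisms $\varphi'_m:A/J^m\ra A'/J'^m$. We have bimodule isomorphisms
$$A/J^m\simeq G(Q_m)\simeq G(A'/J'^m)\t_{A'/J'^m}Q_m .$$
The last bimodule is $A/J^m$ with the left action twisted by $\varphi_m\varphi'_m$. Therefore $\varphi_m\varphi'_m$ is an inner automorphism. By symmetry, so is $\varphi'_m\varphi_m$. Thus the maps $\varphi_m$ define an admissible isomorphism, and Theorem \ref{main} applies. $\Box$

\section{Cancellation of Weyl algebras with polynomial coefficients}

Let $W:=A_n$ have the standard generators $y_1,\ldots,y_{2n}$, and let $B$ be any $K$-algebra. The inner derivations $\d_i:=\ad y_i$ of $B\t W$ commute and are locally nilpotent. They have slices $\pm y_j$, and their ring of invariants is $B$. In the decomposition $B\t W=\oplus_\alpha By^\alpha$ they are, up to sign and order, the formal partial derivatives. The next proof moves one such set of slices to another.

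\begin{theorem}\label{cancel}
Let $\fg$ and $\fh$ be Lie algebras over $K$, with $\fg$ solvable. If $U(\fg)\t A_n\t P_m\simeq U(\fh)\t A_n\t P_m$ for some $n,m\geq0$, then $\fg\simeq\fh$.
\end{theorem}

{\it Proof}. Suppose first that $m=0$, and let $\varphi:A\t W\ra A'\t W$ be an isomorphism. As $W$ is central simple, the ideals of $A\t W$ are the ideals $I\t W$ with $I$ an ideal of $A$. So the rule $\varphi(I\t W)=I^\sharp\t W$ defines a bijection between the ideals of $A$ and $A'$. It preserves products and intersections, and it is compatible with the extension to $\bK$.

The Gelfand--Kirillov dimension of $(A/I)\t W$ is that of $A/I$ plus $2n$. Hence the bijection preserves finiteness of codimension. Over $\bK$, if $I$ is maximal of finite codimension, then $(A/I)\t W$ is a matrix algebra over $W$, which is a domain iff $I$ has codimension one. So the bijection matches the ideals of codimension one, and $\fh$ is solvable. After a twist by some $\s_\l$ it matches the augmentation ideals. By (\ref{ext}) and Proposition \ref{links}, $J^\sharp=J'$.

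Thus $\varphi$ induces a graded isomorphism $\Phi:U(\gr\fg)\t W\ra U(\gr\fh)\t W$. Each $\Phi(y_i)$ has degree $0$, and $\ad\Phi(y_i)$ is locally nilpotent. By Theorem \ref{adnil}, $\Phi(y_i)\in W$. By symmetry, $\Phi(W)=W$. Composing $\varphi$ with an automorphism of $W$, we may assume that $\varphi(y_i)\equiv y_i$ modulo $J'\t W$.

We now work in the algebra $\varprojlim\,(A'/J'^r)\t W$. Suppose that, for some $k\geq1$,
$$\varphi(y_i)\equiv y_i+c_i\mod J'^{k+1}\t W,\qquad c_i\in(J'^k/J'^{k+1})\t W .$$
The relations $[\varphi(y_i),\varphi(y_j)]=[y_i,y_j]$ give $\d_i(c_j)=\d_j(c_i)$. By the Poincar\'e lemma for polynomials, there is $c\in J'^k\t W$ with $\d_i(c)\equiv c_i$ for all $i$. Then
$$(1+c)\varphi(y_i)(1+c)^{-1}\equiv y_i+c_i-\d_i(c)\equiv y_i\mod J'^{k+1}\t W .$$
Repeat this for $k=1,2,\ldots$. The product of the conjugating elements converges. We obtain compatible isomorphisms $(A/J^r)\t W\ra(A'/J'^r)\t W$ that fix all $y_i$. They restrict to isomorphisms $A/J^r\ra A'/J'^r$ of the rings of invariants. These respect the augmentations, because inner automorphisms preserve ideals. By Theorem \ref{main}, $\fg\simeq\fh$.

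For arbitrary $m$ we have $U(\fg)\t P_m=U(\fg\oplus K^m)$, and so $\fg\oplus K^m\simeq\fh\oplus K^m$. It remains to cancel the abelian summand. Let $\fz$ be the centre of $\fg$, and let $\fa$ be a complement to $\fz\cap[\fg,\fg]$ in $\fz$. Then $\fg\simeq(\fg/\fa)\oplus\fa$. Any two such complements are related by an automorphism $1+f$ of $\fg$, where $f:\fg/[\fg,\fg]\ra\fz\cap[\fg,\fg]$ is linear. So $\fg/\fa$ is well defined up to isomorphism, and it does not change when $\fg$ is replaced by $\fg\oplus K^m$. Since $\dim\fg=\dim\fh$, we conclude that $\fg\simeq\fh$. $\Box$

\end{document}
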